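\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\tP}{\tilde\Phi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{\textbf{Estimating Non-separable Matching Models:\\ The Stable Matching Is Almost Logit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the exact likelihood of the stable matching in a finite market with transferable utility when each pair of potential partners has its own shock, so that separability fails. With type I extreme value shocks, we prove that the distribution of the entire matching is within $O(N^{-1/2})$, in total variation, of a multinomial logit over matchings. This holds for arbitrary bounded covariates, with or without singles. As a consequence, a Poisson regression with one fixed effect per individual is asymptotically normal and efficient on data from a single market.
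\end{abstract}

\section*{Introduction}

Most empirical work on matching with transferable utility assumes separability: the unobserved characteristics of the two partners do not interact in their joint surplus. The assumption goes back to Choo and Siow (2006), and Chiappori, Salani\'e and Weiss (2017) and Galichon and Salani\'e (2022a) drew out its consequences. Galichon and Salani\'e (2022b) turned it into two practical estimators. These require finitely many types, and they treat households as independent draws from an infinite market.

The natural alternative gives every pair its own random shock. This model has been regarded as intractable. A matching is stable when it solves a linear program, so its probability is an integral over a polyhedron with one dimension per pair. Fox (2010, 2018) avoids this integral by assuming a rank order property and using maximum score. Chiappori, Nguyen and Salani\'e (2026) study the model mainly by simulation, and they report knowing of no analysis of it, even when pair shocks are the only source of randomness. When utility is \emph{not} transferable, Dagsvik (2000) and Menzel (2015) obtained the limit of the matching frequencies in a large market.

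This paper obtains the distribution of the whole matching, in a market of finite size. Our first result is an exact formula for the likelihood. With type I extreme value shocks it has the form
\[
\Pr(\mu \text{ is stable})\;\propto\;\exp\Big(\sum_{i,j}\mu_{ij}\Phi_{ij}\Big)\,\bar D(\mu),
\]
where $\Phi_{ij}$ is the systematic surplus of the pair $ij$ and $\bar D(\mu)$ is the average of an explicit determinant.

Our main result is that $\bar D$ can be dropped. In a market of size $N$, the stable matching is within $O(N^{-1/2})$ in total variation of the logit distribution that remains, and this rate cannot be improved in general. The market has only about $N^2$ shocks. It nevertheless behaves like a planner who draws an independent shock for each of its superexponentially many matchings. Since the bound is in total variation, it applies to all statistics at once: every test or confidence set that is valid in the logit model is asymptotically valid in the market.

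We use this to show that the Poisson regression of Galichon and Salani\'e (2022b), with different weights and one fixed effect per individual, is efficient in the non-separable model. It needs no cells and no independent sampling, and its usual standard errors are correct.

The closest earlier work on the mathematical side is Mordant (2026). He changes variables from costs to dual potentials and obtains a matrix-tree factor, in order to prove a central limit theorem for the optimal cost of a square matrix of i.i.d.\ uniform entries. The first part of our Theorem~\ref{thm:exact} adapts this device to heterogeneous surpluses and to singles. In his setting the optimal matching is uniform by symmetry, so our main question does not arise. In machine learning, the model without singles is known as the Gumbel-matching distribution. It is used as a heuristic substitute for the logit distribution (Papandreou and Yuille, 2011; Mena et al., 2018), and Theorem~\ref{thm:couples} justifies this practice for bounded scores. The logit distribution itself has been studied by Heilmann and Lieb (1972), Mukherjee (2016), Mukherjee and Tagami (2023), and Duan, Lyu and Powell (2026), among others. Our contribution is to show that a market generates it.

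All proofs are in the Appendix.

\section{The Model}

There is a set $\cI$ of $n$ men and a set $\cJ$ of $m$ women. The symbol $0$ stands for singlehood, and $\cJ_0=\cJ\cup\{0\}$. The possible households form the set
\[
\cA=(\cI\times\cJ)\cup(\cI\times\{0\})\cup(\{0\}\times\cJ).
\]
A \emph{matching} $\mu$ is a subset of $\cA$ in which every individual appears exactly once. We write $\mu_{ij}$ for the indicator of $ij\in\mu$, and $\mu(i)$ or $\mu(j)$ for the partner of an individual. For two matchings, $\cJ(\mu,\mu')$ is the set of women $j$ with $\mu(j)\neq\mu'(j)$.

Household $ij\in\cA$ generates a surplus $\tP_{ij}$. Payoffs $u\in\mathbb R^{\cI}$ and $v\in\mathbb R^{\cJ}$ \emph{support} $\mu$ if, with the convention $u_0=v_0=0$,
\begin{equation}\label{eq:stable}
u_i+v_j\ge \tP_{ij}\quad\text{for all } ij\in\cA,\quad\text{with equality if } ij\in\mu .
\end{equation}
A matching is \emph{stable} if some payoffs support it. Shapley and Shubik (1971) showed that the stable matchings are those that maximize $\sum\mu_{ij}\tP_{ij}$. They also showed that among the supporting payoffs, one has the smallest $u$ and the largest $v$ in every coordinate. We call it \emph{women-optimal}.

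Except where we say otherwise, we maintain the following assumption.

\begin{assumption}[Pair-specific shocks]\label{ass:shocks}
For every $ij\in\cA$, $\tP_{ij}=\Phi_{ij}+\xi_{ij}$. The $\Phi_{ij}$ are real numbers with $\Phi_{i0}=\Phi_{0j}=0$. The $\xi_{ij}$ are independent, with distribution function $\exp(-e^{-t})$.
\end{assumption}

The array $\Phi$ is unrestricted: it may depend on continuous characteristics of both partners, or on pair-level variables such as distance. The unit scale and the zero values for singles are normalizations. We denote $K_{ij}=\exp\Phi_{ij}$ and $K^\mu=\prod_{ij\in\mu}K_{ij}$.

\subsection{Two Distributions on Matchings}

The stable matching $\hat\mu$ is almost surely unique. We denote its distribution by $P$, and we compare it with the \emph{logit distribution}
\[
Q(\mu)=\frac{K^\mu}{Z},\qquad Z=\sum_{\mu'}K^{\mu'} .
\]
The distance between them is $\dtv(P,Q)=\sup_B|P(B)-Q(B)|$, where $B$ ranges over all sets of matchings.

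The distribution $Q$ has a sampling interpretation. Draw independent Poisson counts with means $K_{ij}$, one for each $ij\in\cA$, and condition on every individual appearing exactly once. The result has distribution $Q$. To say that $P$ is close to $Q$ is therefore to say that, given the margins, households can be treated as independent.

\subsection{The Data}

The analyst sees one market. She may observe all of $\hat\mu$, singles included. Alternatively, she may only observe the couples. In that case she conditions on the sets $\cI_1$ and $\cJ_1$ of married men and women, whose common size we denote by $k$. She does not observe payoffs.

\section{The Likelihood}

We first allow for general distributions. Suppose that $\tP_{ij}$ has a density $f_{ij}$ and a distribution function $F_{ij}>0$. For given $(u,v)$, write $h_{ij}=(f_{ij}/F_{ij})(u_i+v_j)$. Let $L_\mu$ be the matrix indexed by the men who are married in $\mu$, with entries
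\[
(L_\mu)_{ii'}=1\{i=i'\}\sum_{j\in\cJ_0}h_{ij}-h_{i\mu(i')} .
\]

Under Assumption~\ref{ass:shocks} it is convenient to work with $b_j=e^{-v_j}$ and $b_0=1$. We define
\[
G_i(b)=\sum_{j\in\cJ_0}K_{ij}b_j,\qquad p_{ij}(b)=\frac{K_{ij}b_j}{G_i(b)},\qquad
w(b)=\frac{\exp(-\sum_{j\in\cJ}b_j)}{\prod_{i\in\cI}G_i(b)} .
\]
The $p_{ij}$ are the logit choice probabilities of man $i$ when woman $j$ costs $v_j$. Let $T$ be the matrix indexed by the women who are married in $\mu$, with entries $T_{jl}=p_{\mu(j)l}(b)$, and let
\[
D(\mu,b)=\det(I-T).
\]
The determinant of an empty matrix is one.

\begin{theorem}[The exact likelihood]\label{thm:exact}
Let $(u,v)$ be the women-optimal payoffs.
\begin{itemize}
\item[(i)] If the $\tP_{ij}$ are independent, with densities $f_{ij}$ and $F_{ij}>0$, then $(\hat\mu,u,v)$ has density
\begin{equation}\label{eq:general}
\prod_{ij\in\cA}F_{ij}(u_i+v_j)\;\prod_{ij\in\mu}h_{ij}\;\det L_\mu .
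\end{equation}
\item[(ii)] Under Assumption~\ref{ass:shocks}, $(\hat\mu,b)$ has density $K^\mu w(b)D(\mu,b)$. In particular,
\begin{equation}\label{eq:exact}
P(\mu)=K^\mu\int_{(0,\infty)^m}w(b)\,D(\mu,b)\,db .
\end{equation}
\end{itemize}
\end{theorem}

Formula~\eqref{eq:exact} replaces an integral over a polyhedron of dimension $nm+n+m$ with a smooth integral of dimension $m$. The weight $w$ does not involve $\mu$, so the only departure from logit comes from $D$.

This determinant is a probability. Let each married man make an independent choice from $\cJ_0$ with probabilities $p_{ij}(b)$, and draw an arrow from his wife to his choice. Then $D(\mu,b)$ is the probability that the arrows contain no cycle. It does not tend to one in large markets, but we now show that it hardly varies with $\mu$.

\section{The Logit Approximation}

\subsection{Markets with Singles}

Let $\kappa_j=\max_{i\in\cI}K_{ij}$ and $\bar\kappa=\sum_{j\in\cJ}\kappa_j$. Let $\Lambda$ be the largest row or column sum of the matrix $(K_{ij})_{\cI\times\cJ}$.

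\begin{theorem}[The stable matching is almost logit]\label{thm:singles}
Under Assumption~\ref{ass:shocks}, the following bounds hold for every $n$, $m$ and $\Phi$.
\begin{itemize}
\item[(i)] We have
\begin{equation}\label{eq:tv}
\dtv(P,Q)\le\Big(\big(\Lambda+\tfrac12\big)\sum_{j\in\cJ}\kappa_j^2\Big)^{1/2}.
\end{equation}
The same bound applies to the distance between the distribution of $(\hat\mu,v)$ and the product of $Q$ with the distribution of $v$.
\item[(ii)] For all matchings $\mu$ and $\mu'$, $|\log P(\mu)-\log Q(\mu)|\le\bar\kappa$ and
\[
\Big|\log\frac{P(\mu)}{P(\mu')}-\sum_{ij}(\mu_{ij}-\mu'_{ij})\Phi_{ij}\Big|\le e^{\bar\kappa}\sum_{j\in\cJ(\mu,\mu')}\kappa_j .
\]
\end{itemize}
\end{theorem}

As in Menzel (2015), the surplus of a pair must be shifted by $-\log N$, with $N=n+m$, to keep a positive share of singles as the market grows. So suppose that $K_{ij}\le C/N$ for all couples. Then $\Lambda\le C$, $\bar\kappa\le C$, and the bound in~\eqref{eq:tv} is $O(N^{-1/2})$. For instance, with $n=m=10{,}000$ and $K_{ij}\le1/n$, no event has probabilities under $P$ and $Q$ that differ by more than $0.013$.

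Part (i) also shows that the women's payoffs are nearly independent of who marries whom. This is the two-sided counterpart of the independence between utility and choice in the one-sided logit model. Part (ii) shows that when two couples swap partners, the log-probability of the matching changes by the change in systematic surplus, up to $O(1/N)$. To this accuracy, the rank order property of Fox (2010) follows from pair-specific shocks.

\subsection{Who Marries Whom}

If we condition on who is married, no shift is needed. For an array or a vector, let $\osc$ denote its largest entry minus its smallest entry.

\begin{theorem}[Couples]\label{thm:couples}
Let Assumption~\ref{ass:shocks} hold, with $\osc(\Phi_{ij})_{\cI\times\cJ}\le\omega$. There is a constant $C_\omega$, which depends only on $\omega$, such that for all sets $\cI_1\subset\cI$ and $\cJ_1\subset\cJ$ of the same size $k\geq1$,
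\[
\dtv\big(P(\cdot\mid\cI_1,\cJ_1),\,Q(\cdot\mid\cI_1,\cJ_1)\big)\le\frac{C_\omega}{\sqrt k}.
\]
The same bound holds with $k=n$ if $n=m$ and singlehood is not allowed.
\end{theorem}

The bound is uniform in the level of the surplus, in the sex ratio and in the number of singles. Its last sentence concerns the classical assignment problem. The permutation $s$ that maximizes $\sum_i(\Phi_{is(i)}+\xi_{is(i)})$ is, up to $C_\omega/\sqrt n$, a draw from the distribution proportional to $\exp\sum_i\Phi_{is(i)}$.

\subsection{Examples}

\subsubsection{A Homogeneous Market}\label{sec:homog}

Take $n=m$ and $K_{ij}=1/n$ for all couples. Then $T$ has rank one, and if $\mu$ has $k$ couples,
\[
\frac{P(\mu)}{Q(\mu)}=\frac{1-\vartheta_n k}{1-\vartheta_n E_Qk},\qquad n\vartheta_n\to\frac{3-\sqrt5}{2}.
\]
Since $k$ has fluctuations of order $\sqrt n$, the distance $\dtv(P,Q)$ is of exact order $n^{-1/2}$ (see Appendix~\ref{app:examples}). The rate in Theorem~\ref{thm:singles} is therefore sharp.

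\subsubsection{Adding Separable Heterogeneity}

Now let men and women have types $x_i$ and $y_j$ in finite sets, and let
\begin{gather*}
\tP_{ij}=\Phi_{x_iy_j}+\varepsilon_{iy_j}+\eta_{x_ij}+\sigma(\xi_{ij}-\log N),\\
\tP_{i0}=\varepsilon_{i0}+\sigma\xi_{i0},\qquad \tP_{0j}=\eta_{0j}+\sigma\xi_{0j}.
\end{gather*}
The vectors $\varepsilon_i$ and $\eta_j$ are independent of each other and of $\xi$, and their distributions depend only on types. For $\sigma=0$ this is the general separable model. For $\sigma>0$, Theorem~\ref{thm:singles} applies conditionally on $(\varepsilon,\eta)$, with $K_{ij}\le CR_iR'_j/N$, where
\[
R_i=\max_y e^{(\varepsilon_{iy}-\varepsilon_{i0})/\sigma},\qquad R'_j=\max_x e^{(\eta_{xj}-\eta_{0j})/\sigma}.
\]
Suppose that $R_i$ and $R'_j$ have finite third moments. Their maxima are then $o_P(N^{1/3})$, so that $\Lambda=o_P(N^{1/3})$ and $\sum_j\kappa_j^2=o_P(N^{-1/3})$. By~\eqref{eq:tv} and bounded convergence, the distance between the distribution of $\hat\mu$ and the \emph{mixed} logit $E_{\varepsilon,\eta}Q$ goes to zero. This covers normal $\varepsilon$ and $\eta$ for every $\sigma>0$, and i.i.d.\ type I extreme value terms of scale $\tau$ when $\sigma>3\tau$.

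\subsubsection{Other Distributions of the Pair Shocks}

When singles are common, only the upper tail of the pair shocks matters.

\begin{proposition}\label{prop:tails}
Modify Assumption~\ref{ass:shocks} by giving the shocks of couples a density $f$ such that $|f(t)-e^{-t}|\le C_0e^{-(1+\delta)t}$ for $t\ge0$, where $1/2<\delta\le1$. If $K_{ij}\le C/N$ for all couples, the distribution of the stable matching is within $O(N^{1/2-\delta})$ of $Q$ in total variation.
\end{proposition}

Logistic, exponential and suitably shifted Laplace shocks satisfy the condition with $\delta=1$.

\section{Estimation by Poisson Regression}

Let $\phi_{ij}\in\mathbb R^d$ be uniformly bounded covariates, with $d$ fixed and $\phi_{i0}=\phi_{0j}=0$. We consider sequences of markets with $N\to\infty$, in two designs.
\begin{itemize}
\item[(A)] \emph{Singles are observed.} Here $N=n+m$ and $\Phi_{ij}=\phi_{ij}\cdot\beta-\log N$ for couples. We set $\cA'=\cA$.
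\item[(B)] \emph{Only couples are observed.} Here $\Phi_{ij}=\phi_{ij}\cdot\beta+c_i+c'_j$. The individual effects $c$ and $c'$ are unknown and may be related to the covariates in any way; we only require that $\osc c$ and $\osc c'$ stay bounded. All probabilities are conditional on $(\cI_1,\cJ_1)$. We set $N=k$ and $\cA'=\cI_1\times\cJ_1$. This design includes balanced markets in which singlehood is not allowed.
\end{itemize}
In both designs, $\hat\beta$ solves
\begin{equation}\label{eq:poisson}
\max_{\beta,\alpha,\gamma}\sum_{ij\in\cA'}\big(\hat\mu_{ij}\theta_{ij}-e^{\theta_{ij}}\big),\qquad
\theta_{ij}=\phi_{ij}\cdot\beta+o_{ij}-\alpha_i-\gamma_j .
\end{equation}
Here $\alpha_0=\gamma_0=0$, and the offset $o_{ij}$ is $-\log N$ for couples and $0$ for singles. Let $\pi^\beta_{ij}=e^{\theta_{ij}}$ be the fitted values after maximizing over the fixed effects $(\alpha,\gamma)$ at a given $\beta$. Define the matrix $H(\beta)$ by
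\begin{equation}\label{eq:H}
t^\top H(\beta)t=\min_{\alpha,\gamma}\sum_{ij\in\cA'}\pi^\beta_{ij}\,(\phi_{ij}\cdot t-\alpha_i-\gamma_j)^2 .
\end{equation}

In design (A), the fitted values satisfy $\pi_{ij}=K_{ij}\pi_{i0}\pi_{0j}$. This has the form of the Dagsvik--Menzel matching function, and it lacks the square root of Choo and Siow. That is why couples receive weight one in~\eqref{eq:poisson}, where Galichon and Salani\'e (2022b) give them weight two. In design (B), $\hat\beta$ is the moment-matching estimator that Dupuy and Galichon (2014) derived from a separable model.

\begin{theorem}[Efficient estimation from one market]\label{thm:poisson}
Let Assumption~\ref{ass:shocks} hold in design (A) or (B), with true parameter $\beta_0$. Suppose that $H(\beta_0)/N$ converges to a positive definite matrix $\Omega$. Let
\[
\Delta_N=N^{-1/2}\sum_{ij\in\cA'}(\hat\mu_{ij}-\pi^{\beta_0}_{ij})\phi_{ij}.
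\]
\begin{itemize}
\item[(i)] $\Delta_N$ converges in distribution to $\mathcal N(0,\Omega)$. For every $t\in\mathbb R^d$, the exact likelihood satisfies
\[
\log\frac{P_{\beta_0+t/\sqrt N}(\hat\mu)}{P_{\beta_0}(\hat\mu)}=t\cdot\Delta_N-\tfrac12t^\top\Omega t+o_P(1).
\]
\item[(ii)] With probability tending to one, $\hat\beta$ exists and is unique. Moreover,
\[
\sqrt N(\hat\beta-\beta_0)=\Omega^{-1}\Delta_N+o_P(1),\qquad H(\hat\beta)/N=\Omega+o_P(1).
\]
\end{itemize}
\end{theorem}

Thus the model is locally asymptotically normal, and $\hat\beta$ attains its efficiency bound $\Omega^{-1}$ (van der Vaart, 1998, chapters 7--9). In design (B) this is the bound for the conditional model, and it would be the same if $c$ and $c'$ were known. There is no first-order incidental parameter bias, even though each individual is seen in only one household. Box~1 summarizes the procedure.

\begin{center}
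\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Box 1: Poisson estimator with pair-specific shocks}
\begin{enumerate}
\item Create one observation for each potential household in $\cA'$. Its outcome is $1$ if the household formed and $0$ otherwise.
\item Run an unweighted Poisson regression on $\phi_{ij}$, with the offset $o_{ij}$ and one fixed effect for each man and each woman.
\item Estimate the variance of $\hat\beta$ by $H(\hat\beta)^{-1}$. This is the $\beta$ block of the conventional inverse information matrix of the regression.
\end{enumerate}
\end{minipage}}
\end{center}

As an illustration, take two types on each side and a surplus $\Phi_{x_iy_j}+\sigma\xi_{ij}$ in design (B). Let $\phi_{ij}$ indicate that both partners have type~2, so that $\beta=(\Phi_{11}+\Phi_{22}-\Phi_{12}-\Phi_{21})/\sigma$. If $\hat\mu_{xy}$ counts the couples in each cell, then
\[
\hat\beta=\log\frac{\hat\mu_{11}\hat\mu_{22}}{\hat\mu_{12}\hat\mu_{21}},\qquad H(\hat\beta)^{-1}=\sum_{x,y}\frac1{\hat\mu_{xy}} .
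\]
An analyst who wrongly uses the Choo and Siow model estimates the double difference of $\Phi$ by $2\hat\beta$. She is right up to the scale factor $2/\sigma$, and her $t$-test for complementarity is valid. This makes precise, for pure pair shocks, the robustness that Chiappori, Nguyen and Salani\'e (2026) conjectured.

\section*{Concluding remarks}

Giving up separability need not make a matching model harder to estimate. With extreme value pair shocks, the market generates a distribution that is asymptotically an exponential family. Continuous covariates and empty cells then cause no difficulty, and neither does the dependence between households in the same market.

The results have limits. Theorem~\ref{thm:exact}(i) covers normal pair shocks, but the logit approximation is proved only for extreme value shocks and for the tails in Proposition~\ref{prop:tails}. The constant $C_\omega$ in our proof of Theorem~\ref{thm:couples} grows very fast with $\omega$. Finally, when separable terms $\varepsilon$ and $\eta$ are also present, we have reduced the model to a mixed logit, but we have not studied the estimation of their distribution.

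\section*{References}
{\small
\begin{description}
\item Bayati, M., Gamarnik, D., Katz, D., Nair, C., and Tetali, P. (2007). Simple deterministic approximation algorithms for counting matchings. \emph{Proceedings of STOC}.
\item Chiappori, P.-A., Nguyen, D. L., and Salani\'e, B. (2026). The econometrics of matching with transferable utility: A progress report. arXiv:2604.16127.
\item Chiappori, P.-A., Salani\'e, B., and Weiss, Y. (2017). Partner choice, investment in children, and the marital college premium. \emph{American Economic Review}, 107.
\item Choo, E., and Siow, A. (2006). Who marries whom and why. \emph{Journal of Political Economy}, 114.
\item Dagsvik, J. (2000). Aggregation in matching markets. \emph{International Economic Review}, 41.
\item Duan, D., Lyu, H., and Powell, W. (2026). Poisson contingency tables, Gibbs permutations, and entropic optimal transport. arXiv:2610.14616.
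\item Dupuy, A., and Galichon, A. (2014). Personality traits and the marriage market. \emph{Journal of Political Economy}, 122.
\item Fox, J. (2010). Identification in matching games. \emph{Quantitative Economics}, 1.
\item Fox, J. (2018). Estimating matching games with transfers. \emph{Quantitative Economics}, 9.
\item Galichon, A., and Salani\'e, B. (2022a). Cupid's invisible hand: Social surplus and identification in matching models. \emph{Review of Economic Studies}, 89.
\item Galichon, A., and Salani\'e, B. (2022b). Estimating separable matching models. arXiv:2204.00362.
\item Heilmann, O., and Lieb, E. (1972). Theory of monomer-dimer systems. \emph{Communications in Mathematical Physics}, 25.
\item Jerrum, M., and Sinclair, A. (1989). Approximating the permanent. \emph{SIAM Journal on Computing}, 18.
\item McCullagh, P. (2014). An asymptotic approximation for the permanent of a doubly stochastic matrix. \emph{Journal of Statistical Computation and Simulation}, 84.
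\item Mena, G., Belanger, D., Linderman, S., and Snoek, J. (2018). Learning latent permutations with Gumbel-Sinkhorn networks. \emph{Proceedings of ICLR}.
\item Menzel, K. (2015). Large matching markets as two-sided demand systems. \emph{Econometrica}, 83.
\item Mordant, G. (2026). A central limit theorem for the random assignment problem. arXiv:2608.05123.
\item Mukherjee, S. (2016). Estimation in exponential families on permutations. \emph{Annals of Statistics}, 44.
\item Mukherjee, S., and Tagami, D. (2023). Inference on a class of exponential families on permutations. arXiv:2304.04074.
\item Papandreou, G., and Yuille, A. (2011). Perturb-and-MAP random fields. \emph{Proceedings of ICCV}.
\item Shapley, L., and Shubik, M. (1971). The assignment game I: The core. \emph{International Journal of Game Theory}, 1.
\item Sinkhorn, R. (1964). A relationship between arbitrary positive matrices and doubly stochastic matrices. \emph{Annals of Mathematical Statistics}, 35.
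\item van der Vaart, A. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\end{description}}

\appendix
\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:exact}}

Fix $\mu$. Call $j\in\cJ_0$ \emph{terminal} if $j=0$ or $j$ is single in $\mu$. Call a pair \emph{tight} if~\eqref{eq:stable} holds for it with equality. Let $g$ be a map from the married men to $\cJ_0$. It defines a walk that goes from man $i$ to the husband of $g(i)$, and stops if $g(i)$ is terminal. We say that $g$ is \emph{acyclic} if the walk stops from every starting point. This implies $g(i)\ne\mu(i)$.

\emph{Step 1: supporting payoffs $(u,v)$ are women-optimal if and only if there is an acyclic $g$ such that all pairs $(i,g(i))$ are tight.}

Suppose that such a $g$ exists, and let $(u',v')$ also support $\mu$. The payoffs of singles are the same in both. If $v'_{g(i)}\le v_{g(i)}$, then
\[
u'_i\ge\tP_{ig(i)}-v'_{g(i)}\ge u_i,
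\]
and hence $v'_{\mu(i)}\le v_{\mu(i)}$. Induction on the length of the walk gives $u'\ge u$ and $v'\le v$.

Conversely, let $(u,v)$ be women-optimal. Let $R$ be the set of married men from whom no walk along tight pairs reaches a terminal element. If $i\in R$ and $ij$ is tight, then $j$ is the wife of a man in $R$. We can therefore move a small common amount from the men in $R$ to their wives without violating~\eqref{eq:stable}. By optimality, $R$ is empty. Taking $g(i)$ to be the first step of a shortest tight walk from $i$ gives an acyclic map.

\emph{Step 2: change of variables.} For an acyclic $g$, let $\cA_g$ consist of the households in $\mu$ and the pairs $(i,g(i))$. It has $n+m$ elements. The equations $u_i+v_j=\tP_{ij}$ for $ij\in\cA_g$ can be solved one unknown at a time. We start with the singles. Whenever $v_{g(i)}$ is known, we obtain $u_i$ and then $v_{\mu(i)}$. The system is thus triangular with unit diagonal, and its Jacobian has absolute value one.

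Let $E_g$ be the event that its solution satisfies all the other inequalities in~\eqref{eq:stable}. By Step 1, the union of the $E_g$ is the event that $\mu$ is stable, and on $E_g$ the solution is women-optimal. If $g\ne g'$, then on $E_g\cap E_{g'}$ some $\tP_{ij}$ with $ij\notin\cA_g$ equals a fixed linear function of the surpluses in $\cA_g$. This has probability zero. By independence, the density of $(\hat\mu,u,v)$ is
\[
\sum_{g\text{ acyclic}}\ \prod_{ij\in\cA_g}f_{ij}\prod_{ij\notin\cA_g}F_{ij}
=\prod_{ij\in\cA}F_{ij}\prod_{ij\in\mu}h_{ij}\sum_{g\text{ acyclic}}\prod_ih_{ig(i)},
\]
where $f_{ij}$ and $F_{ij}$ are evaluated at $u_i+v_j$.

\emph{Step 3: the last sum equals $\det L_\mu$.} This is the matrix-tree theorem. By linearity in each row,
\[
\det L_\mu=\sum_g\prod_ih_{ig(i)}\det(I-M_g),
\]
where the sum is over all maps $g$ and $M_g$ is the zero-one transition matrix of the walk. If $g$ is acyclic, $M_g$ is nilpotent and $\det(I-M_g)=1$. Otherwise, the indicator of the men from whom the walk never stops is a nonzero fixed vector of $M_g$, and the determinant is zero. This proves (i). The same expansion gives the interpretation of $D$ as a probability.

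\emph{Step 4: extreme value shocks.} Let $a_i=e^{-u_i}$ and $a_0=1$. Then $h_{ij}=K_{ij}a_ib_j$ and $F_{ij}=e^{-h_{ij}}$. The three factors in~\eqref{eq:general} become
\[
\exp\Big(-\sum_{j\in\cJ}b_j-\sum_{i\in\cI}a_iG_i\Big),\qquad K^\mu\prod_ia_i\prod_jb_j,\qquad D(\mu,b)\prod_{i\text{ married}}a_iG_i .
\]
The product $\prod a_i\prod b_j$ converts $du\,dv$ into $da\,db$. Finally,
\[
\int_0^\infty e^{-a_iG_i}da_i=\int_0^\infty a_iG_ie^{-a_iG_i}da_i=\frac1{G_i}.
\]
Each man thus contributes the same factor whether he is married or not, and (ii) follows. \qed

\subsection{Proof of Theorem~\ref{thm:singles}}

Let $\nu$ be the probability distribution with density proportional to $w$, and let $\bar D(\mu)=E_\nu D(\mu,b)$. By~\eqref{eq:exact},
\begin{equation}\label{eq:ratio}
P(\mu)=Q(\mu)\,\bar D(\mu)/E_Q\bar D .
\end{equation}
The function $w$ is the integral over $a\in(0,\infty)^n$ of $\exp(-\sum a_i-\sum b_j-\sum K_{ij}a_ib_j)$, where the sums exclude the index $0$. Under $\nu$ we can therefore write
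\begin{equation}\label{eq:nu}
b_j=\frac{e_j}{1+\sum_{i\in\cI}K_{ij}a_i},
\end{equation}
where $a$ is a positive random vector and the $e_j$ are i.i.d.\ standard exponential variables, independent of $a$. In particular, $E_\nu b_j\le1$.

We view $T$ as the transition matrix of a Markov chain on the married women, which stops when it reaches a terminal element. The entry $((I-T)^{-1})_{jj}$ is the expected number of visits to $j$, starting from $j$. By Cramer's rule,
\begin{equation}\label{eq:return}
\det(I-T)=(1-r_j)\det(I-T)_{-j,-j},
\end{equation}
where $r_j$ is the probability of returning to $j$, and the minor omits row and column $j$.

\begin{lemma}\label{lem:lip}
For all $\mu$, $\mu'$ and $b$, we have $\exp(-\sum_j\kappa_jb_j)\le D(\mu,b)\le1$ and
\[
|\log D(\mu,b)-\log D(\mu',b)|\le\sum_{j\in\cJ(\mu,\mu')}\kappa_jb_j .
\]
\end{lemma}

\begin{proof}
The minor in~\eqref{eq:return} is the value of $D$ after $j$ and her husband divorce. At each step of the chain, the probability of moving to $j$ is at most $\kappa_jb_j$ times the probability of moving to $0$, since $p_{ij}/p_{i0}=K_{ij}b_j$. Summing over the steps up to the first return or stop gives $r_j\le\kappa_jb_j(1-r_j)$. Hence $1/(1-r_j)\le1+\kappa_jb_j$, and the divorce raises $\log D$ by an amount in $[0,\kappa_jb_j]$.

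Divorcing all couples gives the first claim. For the second, both $\mu$ and $\mu'$ can be reduced to the matching formed by their common couples by divorcing women in $\cJ(\mu,\mu')$.
\end{proof}

\emph{Part (ii).} Lemma~\ref{lem:lip} and Jensen's inequality give $e^{-\bar\kappa}\le\bar D\le1$. Since $D\le1$, the lemma also gives $|\bar D(\mu)-\bar D(\mu')|\le\sum_{j\in\cJ(\mu,\mu')}\kappa_j$. Both bounds now follow from~\eqref{eq:ratio}.

\emph{Part (i).} Fix $b$ and let $\zeta(\mu)^2=D(\mu,b)/E_QD(\cdot,b)$, with $\zeta>0$. By Theorem~\ref{thm:exact}, $\zeta^2$ is the density of $P(\cdot\mid b)$ with respect to $Q$. Applying the Cauchy--Schwarz inequality to $\frac12E_Q|\zeta-1|(\zeta+1)$ gives
\begin{equation}\label{eq:hell}
\dtv(P(\cdot\mid b),Q)^2\le1-(E_Q\zeta)^2=\Var_Q\zeta .
\end{equation}

We bound this variance by switching along alternating paths, an operation familiar from Jerrum and Sinclair (1989). Let $\mu$ and $\mu'$ be independent draws from $Q$, viewed as sets of couples. The connected components of their symmetric difference $\mu\triangle\mu'$ are alternating paths and cycles. Exchanging the roles of $\mu$ and $\mu'$ on one component does not change $K^\mu K^{\mu'}$. Conditionally on $\mu\cap\mu'$ and $\mu\triangle\mu'$, we can therefore write $(\mu,\mu')=(\mu[s],\mu[-s])$, where $s$ consists of independent fair signs, one for each component $\Gamma$.

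Let $s^\Gamma$ be $s$ with the sign of $\Gamma$ reversed. The Efron--Stein inequality gives
\[
E_s\big(\zeta(\mu[s])-\zeta(\mu[-s])\big)^2\le4\Var_s\zeta(\mu[s])\le\sum_\Gamma E_s\big(\zeta(\mu[s])-\zeta(\mu[s^\Gamma])\big)^2 .
\]
By symmetry, each term on the right is twice the expectation of the squared positive part. Since $\Var_Q\zeta=\frac12E(\zeta(\mu)-\zeta(\mu'))^2$, we obtain
\[
\Var_Q\zeta\le E\sum_\Gamma\big(\zeta(\mu)-\zeta(\mu\triangle\Gamma)\big)_+^2 .
\]
Let $\ell_\Gamma$ be the sum of $\kappa_jb_j$ over the women in $\Gamma$. By Lemma~\ref{lem:lip}, $\zeta(\mu\triangle\Gamma)\ge\zeta(\mu)e^{-\ell_\Gamma/2}\ge\zeta(\mu)(1-\ell_\Gamma/2)$. Let $N_j$ be the number of women in the component of $j$, with $N_j=0$ if she is in none. The Cauchy--Schwarz inequality gives $\sum_\Gamma\ell_\Gamma^2\le\sum_jN_j\kappa_j^2b_j^2$. Hence
\begin{equation}\label{eq:var}
\Var_Q\zeta\le\frac14E\Big[\zeta(\mu)^2\sum_j\kappa_j^2b_j^2\,E(N_j\mid\mu)\Big].
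\end{equation}

We claim that $E(N_j\mid\mu)\le1+2\Lambda$ for every $\mu$. Let $Z(\cM)$ be the logit normalizing constant of a submarket $\cM$, and let $K_{zz'}$ be the weight of the couple formed by individuals $z$ and $z'$. For $z\in\cM$,
\begin{equation}\label{eq:rec}
Z(\cM)=Z(\cM-z)+\sum_{z'}K_{zz'}Z(\cM-z-z')\le(1+\Lambda)Z(\cM-z),
\end{equation}
where $z'$ ranges over the other side of $\cM$. So in any submarket, $z$ is single with logit probability at least $1/(1+\Lambda)$.

Now follow the component from $j$ in one of its two directions. At each stage we reveal the $\mu'$-partner of the current individual, and we move on to the $\mu$-partner of that person. We stop when we meet a single or come back to $j$. Given the couples revealed so far, the rest of $\mu'$ is logit on the remaining submarket, which contains the current individual. Each query thus finds a partner with probability at most $\Lambda/(1+\Lambda)$, and the expected number of successful queries is at most $\Lambda$. Each of them adds at most one woman. Counting both directions and $j$ herself proves the claim.

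Since $E_Q\zeta^2=1$, \eqref{eq:hell} and~\eqref{eq:var} give
\[
\dtv(P(\cdot\mid b),Q)^2\le\frac{1+2\Lambda}4\sum_j\kappa_j^2b_j^2 .
\]
We now average over the equilibrium distribution of $b$. Stability implies $v_j\ge\xi_{0j}$, so $b_j$ is at most the standard exponential variable $e^{-\xi_{0j}}$, and $Eb_j^2\le2$. By Jensen's inequality, $E\,\dtv(P(\cdot\mid b),Q)$ is at most the right-hand side of~\eqref{eq:tv}. This expectation is the distance between the two joint distributions in the theorem, and it is at least $\dtv(P,Q)$. \qed

\subsection{Proof of Theorem~\ref{thm:couples}}

Let $c=e^{-\omega}$, and let $\bar K$ be the smallest $K_{ij}$ over couples. Merge all terminal elements into one state $\partial$. Define a probability vector $\bar p=\bar p(b)$ on $\cJ_1\cup\{\partial\}$ by
\[
\bar p_j=\frac{\bar Kb_j}{1+\bar K\sum_{l\in\cJ}b_l},\qquad
\bar p_\partial=\frac{1+\bar K\sum_{l\in\cJ\setminus\cJ_1}b_l}{1+\bar K\sum_{l\in\cJ}b_l}.
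\]
Let $\mathcal R$ be the set of probability vectors $r$ such that $c\bar p\le r\le\bar p/c$. Since $\bar K\le K_{ij}\le\bar K/c$, the choice probabilities of every man belong to $\mathcal R$. We say that a matrix indexed by $\cJ_1$ has rows in $\mathcal R$ if each row does once we append its missing mass at $\partial$.

\begin{lemma}\label{lem:row}
If $T$ and $T'$ have rows in $\mathcal R$ and differ only in row $j$, then
\[
\det(I-T')\le(1+C_1\bar p_j)\det(I-T),\qquad C_1=2c^{-4}.
\]
\end{lemma}

\begin{proof}
Let $\psi_l$ be the probability that the chain started at $l$ reaches $\partial$ before $j$, with $\psi_j=0$ and $\psi_\partial=1$. It does not depend on row $j$. By~\eqref{eq:return}, if row $j$ is $r$ then the determinant is proportional to $r\cdot\psi$.

Let $\psi^+=r^+\cdot\psi$ and $\psi^-=r^-\cdot\psi$ be the maximum and the minimum of $r\cdot\psi$ over $\mathcal R$, and let $y_l=\psi_l-\psi^-$. For $l\notin\{j,\partial\}$, conditioning on the first step shows that $0\le y_l\le\psi^+-\psi^-$. Also, $y_j=-\psi^-$ and $y_\partial\ge0$. From $r^-\cdot y=0$ we get $r^-_\partial y_\partial\le r^-_j\psi^-$, and hence $\bar p_\partial y_\partial\le c^{-2}\bar p_j\psi^-$.

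The vectors $r^\pm-c\bar p$ are nonnegative and have mass $1-c$. Therefore
\begin{align*}
\psi^+-\psi^-&=(r^+-c\bar p)\cdot y-(r^--c\bar p)\cdot y\\
&\le(1-c)(\psi^+-\psi^-)+c^{-1}\bar p_\partial y_\partial+c^{-1}\bar p_j\psi^- .
\end{align*}
It follows that $\psi^+-\psi^-\le2c^{-4}\bar p_j\psi^-$.
\end{proof}

If all rows equal $\bar p$, the determinant is $\bar p_\partial$. Now let $\mu$ and $\mu'$ have married sets $(\cI_1,\cJ_1)$. Changing one row at a time, Lemma~\ref{lem:row} gives $e^{-C_1}\bar p_\partial\le D(\mu,b)\le e^{C_1}\bar p_\partial$ and
\[
|D(\mu,b)-D(\mu',b)|\le C_1e^{C_1}\sum_{j\in\cJ(\mu,\mu')}\bar p_\partial\bar p_j .
\]
To average over $\nu$, we use~\eqref{eq:nu} and set $b^\circ_j=e_j/(1+\bar K\sum_ia_i)$. Then $cb^\circ\le b\le b^\circ$, so each coordinate of $\bar p(b)$ is within a factor $1/c$ of the same coordinate of $\bar p(b^\circ)$. Since $b^\circ$ is exchangeable, for $j\in\cJ_1$ we have
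\[
E_\nu[\bar p_\partial\bar p_j]\le c^{-2}E[\bar p_\partial(b^\circ)\bar p_j(b^\circ)]\le\frac{c^{-2}}kE\bar p_\partial(b^\circ)\le\frac{c^{-3}}kE_\nu\bar p_\partial .
\]
Let $\rho$ be the density of $P(\cdot\mid\cI_1,\cJ_1)$ with respect to $Q(\cdot\mid\cI_1,\cJ_1)$. By~\eqref{eq:ratio}, it is $\bar D$ divided by its conditional mean. We have shown that
\begin{equation}\label{eq:rholip}
|\rho(\mu)-\rho(\mu')|\le C_2\,\frac{|\cJ(\mu,\mu')|}{k},\qquad C_2=C_1e^{2C_1}c^{-3}.
\end{equation}

\begin{lemma}\label{lem:couple}
Take two submarkets with $k$ individuals on each side, which differ by the replacement of one individual. Their logit distributions on matchings without singles can be coupled so that each individual common to both has different partners with probability at most $2c^{-6}/k$.
\end{lemma}

\begin{proof}
Let $\epsilon_k$ be the best such bound over all pairs of submarkets of size $k$, with $\epsilon_0=0$. Swapping the partners in two couples changes $K^\mu$ by a factor of at most $c^{-2}$. Hence every couple has probability between $c^2/k$ and $c^{-2}/k$.

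Let $z$ and $z'$ be the individual who is replaced and the replacement. Couple their partners $t$ and $t'$ so that $t=t'$ with probability at least $c^2$. If $t=t'$, the remaining markets are identical and we use the same matching in both. If $t\neq t'$, they have size $k-1$ and again differ by one individual, so we continue recursively. A given common individual belongs to $\{t,t'\}$ with probability at most $2c^{-2}/k$. Thus
\[
\epsilon_k\le2c^{-2}/k+(1-c^2)\epsilon_{k-1}.
\]
Since $k/(k-s)\le s+1$ for $0\le s<k$, iterating gives
\[
k\epsilon_k\le2c^{-2}\sum_{s\ge0}(s+1)(1-c^2)^s=2c^{-6}.\qedhere
\]
\end{proof}

Under $Q(\cdot\mid\cI_1,\cJ_1)$, reveal the wives of the $k$ men one at a time. At any stage, two different values of the next wife leave two markets that differ by one woman. By Lemma~\ref{lem:couple}, they can be coupled so that the expected number of women with different husbands is at most $2+2c^{-6}$. By~\eqref{eq:rholip}, the increments of the Doob martingale of $\rho$ are bounded by $C_3/k$, where $C_3=C_2(2+2c^{-6})$. Hence $\Var\rho\le C_3^2/k$, and the total variation distance $\frac12E|\rho-1|$ is at most $C_3/(2\sqrt k)$.

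Finally, let $n=m$, add a constant to the surplus of every couple, and let this constant go to infinity. This changes neither $\omega$ nor $Q(\cdot\mid\cI,\cJ)$. With probability tending to one everyone is married, in which case $\hat\mu$ is the optimal matching without singles. The bound passes to the limit. \qed

\subsection{Proof of Theorem~\ref{thm:poisson}}

Let $\hat S=\sum\hat\mu_{ij}\phi_{ij}$. Each individual belongs to exactly one household. Up to a term that does not involve $\beta$, the objective in~\eqref{eq:poisson}, maximized over the fixed effects, is therefore $\beta\cdot\hat S-\cW(\beta)$, where
\[
\cW(\beta)=\min_{\alpha,\gamma}\Big(\sum_i\alpha_i+\sum_j\gamma_j+\sum_{ij\in\cA'}e^{\theta_{ij}}\Big).
\]
In design (A), the minimand is strictly convex and coercive. In design (B), the minimum is attained at the unique doubly stochastic matrix obtained by rescaling the rows and columns of $K$ (Sinkhorn, 1964). In both cases, the fitted values of the households that contain a given individual sum to one. The envelope and implicit function theorems give $\nabla\cW=\sum\pi^\beta_{ij}\phi_{ij}$ and $\nabla^2\cW=H$.

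Let $Q_\beta$ be the logit distribution and $Z(\beta)$ its normalizing constant. In design (B) we mean the conditional distribution. The effects $c$ and $c'$ cancel from it, and we set them to zero in defining $K$ and $Z$. Let $Q_\beta(ij)$ be the probability of the couple $ij$.

\begin{lemma}\label{lem:fit}
Uniformly over $\beta$ and $\beta'$ in a compact set,
\begin{itemize}
\item[(a)] $|\log\pi^\beta_{ij}-\log\pi^{\beta'}_{ij}|\le C\|\beta-\beta'\|$ for all $ij\in\cA'$;
\item[(b)] $|\log Q_\beta(ij)-\log\pi^\beta_{ij}|\le C/N$ for all couples in $\cA'$.
\end{itemize}
\end{lemma}

Estimates of this kind are familiar. The argument for design (A) uses the recursion of Heilmann and Lieb (1972), as in Bayati et al.\ (2007). For design (B), see McCullagh (2014) on the link between permanents and doubly stochastic scaling.

\begin{proof}
\emph{Design (A).} Let $\Lambda=O(1)$ bound the row and column sums of $K$ on the compact set, and let $\kappa=O(1/N)$ bound its entries. Put $\lambda=\Lambda/(1+\Lambda)$. If $y$ and $y'$ are positive vectors whose sums are at most $\Lambda$, differentiating along their geometric interpolation gives
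\begin{equation}\label{eq:contract}
\Big|\log\Big(1+\sum y_z\Big)-\log\Big(1+\sum y'_z\Big)\Big|\le\lambda\max_z|\log y_z-\log y'_z| .
\end{equation}
Let $\pi_z\le1$ be the fitted value for individual $z$ being single. The first-order conditions are
\[
1/\pi_z=1+\sum_{z'}K_{zz'}\pi_{z'},\qquad \pi_{ij}=K_{ij}\pi_i\pi_j .
\]
If $x=\max_z|\log\pi^\beta_z-\log\pi^{\beta'}_z|$, then~\eqref{eq:contract} gives $x\le\lambda(x+C\|\beta-\beta'\|)$. This proves (a).

Let $q_z^{\cM}=Z(\cM-z)/Z(\cM)$. By~\eqref{eq:rec},
\[
1/q_z^{\cM}=1+\sum_{z'}K_{zz'}q_{z'}^{\cM-z}.
\]
Let $x_1$ be the maximum of $|\log q_z^{\cM}-\log q_z^{\cM-s}|$ over all submarkets $\cM$ and distinct $z,s\in\cM$. Dropping the term $z'=s$ from the sum, if there is one, changes the logarithm of the right-hand side by at most $\kappa$. Replacing $\cM-z$ with $\cM-z-s$ in the other terms changes it by at most $\lambda x_1$. Hence $x_1\le\kappa+\lambda x_1$, that is, $x_1\le(1+\Lambda)\kappa$.

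Now let $\cM$ be the whole market, and let $x_2=\max_z|\log q_z^{\cM}-\log\pi_z|$. Comparing the two recursions gives $x_2\le\lambda(x_2+x_1)$, so that $x_2\le\Lambda x_1$. Since $Q_\beta(ij)=K_{ij}q_i^{\cM}q_j^{\cM-i}$, part (b) follows.

\emph{Design (B).} Let $\omega$ bound $\osc\log K$ on the compact set, and let $\pi=\pi^\beta$. Suppose that $\pi'_{ij}=\pi_{ij}e^{\chi_{ij}-\alpha_i-\gamma_j}$ is also doubly stochastic, where $|\chi_{ij}|\le\bar\chi$. We first show that
\begin{equation}\label{eq:sink}
|\log\pi'_{ij}-\log\pi_{ij}|\le6e^{2\omega}\bar\chi .
\end{equation}
The row constraints give $|\alpha_i-\log\sum_j\pi_{ij}e^{-\gamma_j}|\le\bar\chi$. The logarithm equals minus the integral over $s\in[0,1]$ of the mean of $\gamma_j$ under probabilities proportional to $\pi_{ij}e^{-s\gamma_j}$. For two values of $i$, these probabilities are within a factor $e^{2\omega}$ of each other, so the two means differ by at most $(1-e^{-2\omega})\osc\gamma$. Hence
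\[
\osc\alpha\le2\bar\chi+(1-e^{-2\omega})\osc\gamma .
\]
The column constraints give the same inequality with $\alpha$ and $\gamma$ exchanged. Both oscillations are therefore at most $2e^{2\omega}\bar\chi$, and $\osc\log(\pi'/\pi)\le6e^{2\omega}\bar\chi$. As $\pi$ and $\pi'$ have the same total mass, zero lies between the extremes of $\log(\pi'/\pi)$. This proves~\eqref{eq:sink}, and (a) follows.

For (b), let $Z_{ij}$ be the normalizing constant of the market without $i$ and $j$, so that $Q_\beta(ij)=K_{ij}Z_{ij}/Z$. For $l\ne j$, substituting $l$ for $j$ in a matching shows that
\[
Z_{ij}/Z_{il}=E\big[K_{\mu(j)l}/K_{\mu(j)j}\big],
\]
where $\mu$ is logit on the market without $i$ and $l$. The ratio inside the expectation lies in $[e^{-\omega},e^\omega]$. By Lemma~\ref{lem:couple}, replacing $i$ with another man $i'$ changes the expectation by $O(1/N)$. Fixing $i'$ and $l$, we get
\[
\log Z_{ij}=\log Z_{il}+\log Z_{i'j}-\log Z_{i'l}+O(1/N)
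\]
uniformly in $(i,j)$. The doubly stochastic matrix $(Q_\beta(ij))$ thus has the form of $\pi'$ with $\bar\chi=O(1/N)$, and~\eqref{eq:sink} gives (b).
\end{proof}

Write $\beta_t=\beta_0+t/\sqrt N$. By Lemma~\ref{lem:fit}(a) and~\eqref{eq:H}, $H(\beta)$ lies between $e^{-C\|\beta-\beta_0\|}H(\beta_0)$ and $e^{C\|\beta-\beta_0\|}H(\beta_0)$ for $\beta$ near $\beta_0$. Uniformly for bounded $t$, it follows that
\begin{equation}\label{eq:quad}
(\beta_t-\beta_0)\cdot\hat S-\cW(\beta_t)+\cW(\beta_0)=t\cdot\Delta_N-\tfrac12t^\top\Omega t+o(1),
\end{equation}
with a non-random remainder. By Lemma~\ref{lem:fit}(b),
\[
\nabla\log Z(\beta)=\sum Q_\beta(ij)\phi_{ij}=\nabla\cW(\beta)+O(1).
\]
We may therefore replace $\cW$ with $\log Z$ in~\eqref{eq:quad}, at a cost of $O(N^{-1/2})$. This gives
\begin{equation}\label{eq:lanQ}
\log\frac{Q_{\beta_t}(\hat\mu)}{Q_{\beta_0}(\hat\mu)}=t\cdot\Delta_N-\tfrac12t^\top\Omega t+o(1),
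\end{equation}
again with a non-random remainder. The likelihood ratio has mean one under $Q_{\beta_0}$, so $E_{Q_{\beta_0}}e^{t\cdot\Delta_N}\to e^{t^\top\Omega t/2}$ for every $t$. Hence $\Delta_N$ converges to $\mathcal N(0,\Omega)$ under $Q_{\beta_0}$.

Theorem~\ref{thm:singles} in design (A), and Theorem~\ref{thm:couples} in design (B), show that $\dtv(P_{\beta_t},Q_{\beta_t})\to0$ for every $t$. Taking $t=0$, $\Delta_N$ has the same limit under $P_{\beta_0}$. For general $t$, the ratio $P_{\beta_t}/Q_{\beta_t}$ tends to one in $Q_{\beta_t}$-probability. By~\eqref{eq:lanQ} and Le Cam's first lemma, $Q_{\beta_t}$ and $Q_{\beta_0}$ are mutually contiguous. The ratio thus tends to one in $Q_{\beta_0}$-probability, and hence in $P_{\beta_0}$-probability. Combining this with~\eqref{eq:lanQ} proves (i).

The null space of $H(\beta)$ does not depend on $\beta$, so the left-hand side of~\eqref{eq:quad} is strictly concave in $t$ for large $N$. Fix $\epsilon>0$. Since $\Delta_N$ is tight, \eqref{eq:quad} shows that with probability tending to one, this function is larger at $\Omega^{-1}\Delta_N$ than anywhere on the sphere of radius $\epsilon$ around that point. Its unique maximizer $\sqrt N(\hat\beta-\beta_0)$ then lies inside the sphere. The bounds on $H(\beta)$ give the last claim in (ii). \qed

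\subsection{Proofs for the Examples}\label{app:examples}

\emph{The homogeneous market.} Let $\bar b=\sum_jb_j/n$. All rows of $T$ are equal, so $D(\mu,b)$ is one minus the sum of $b_j/(n+n\bar b)$ over the married women. By exchangeability, $\bar D(\mu)=1-\vartheta_nk$, where $n\vartheta_n=E_\nu[\bar b/(1+\bar b)]$. Under $\nu$, the density of $\bar b$ is proportional to $t^{n-1}e^{-nt}(1+t)^{-n}$. By Laplace's method it concentrates at $(\sqrt5-1)/2$, which gives the limit of $n\vartheta_n$. From~\eqref{eq:ratio},
\[
\dtv(P,Q)\ge\tfrac12\vartheta_nE_Q|k-E_Qk| .
\]
This market is design (A) with $\phi_{ij}=1$ for couples and $\beta_0=\log2$. The ratio $H(\beta_0)/N$ is a positive constant. The previous proof shows that $(k-E_Qk)/\sqrt N$ has a nondegenerate normal limit under $Q$. Hence $\liminf\sqrt n\,\dtv(P,Q)>0$.

\emph{Proof of Proposition~\ref{prop:tails}.} Condition on the shocks of singles, and let $t_{ij}=\xi_{i0}+\xi_{0j}-\Phi_{ij}$. A couple with $\xi_{ij}<t_{ij}$ never forms. The stable matching is thus almost surely a function of the independent variables $\max(\xi_{ij},t_{ij})$.

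Let $f^0$ be the extreme value density, and let $F$ and $F^0$ be the two distribution functions. The squared Hellinger distance between the two distributions of $\max(\xi,t)$ is
\[
\big(\sqrt{F(t)}-\sqrt{F^0(t)}\big)^2+\int_t^\infty\big(\sqrt f-\sqrt{f^0}\big)^2 .
\]
For $s\ge0$ we have $F^0(s)\ge e^{-1}$, $f^0(s)\ge e^{-1-s}$ and $|f(s)-f^0(s)|\le(C_0+1)e^{-(1+\delta)s}$. Using $(\sqrt x-\sqrt y)^2\le(x-y)^2/y$, the display is at most $C'e^{-(1+2\delta)t}$ for $t\ge0$. It never exceeds $2$, so the same bound holds for all $t$ if we take $C'\geq 2$.

Squared Hellinger distances are subadditive over independent coordinates, and they dominate squared total variation distances. Averaging over the shocks of singles, the squared distance between the new distribution of $\hat\mu$ and $P$ is at most
\[
C'\sum_{i,j}Ee^{-(1+2\delta)t_{ij}}=C''\sum_{i,j}K_{ij}^{1+2\delta}=O(N^{1-2\delta}).
\]
The equality holds because $e^{-\xi_{i0}}$ and $e^{-\xi_{0j}}$ are independent standard exponential variables. Theorem~\ref{thm:singles} and the triangle inequality complete the proof. \qed

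\end{document}
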